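\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newcommand{\ii}{{\rm i}}
\newcommand{\ee}{{\rm e}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Sym}{\operatorname{Sym}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{\Large\bf Hyperbolic Ruijsenaars eigenfunctions as modular kernels for the elliptic Calogero-Sutherland model}
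\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We determine how the regular solutions of the non-stationary elliptic Calogero-Sutherland equation transform under $\tau\to-1/\tau$, for any number $N$ of particles and any negative level. The transformation is the eigenfunction transform of the $N$-particle hyperbolic Ruijsenaars model. At the origin, these solutions reduce to Nekrasov's instanton series for the $U(N)$ gauge theory with adjoint matter. We thus obtain, for all $N$, the $S$-duality transformation of this series and the modular invariance of the corresponding four-sphere partition function.

\begin{flushleft}{\bf Keywords:} {\small Ruijsenaars models; elliptic Calogero-Sutherland model; modular transformations; Nekrasov functions}\end{flushleft}
\end{abstract}

\section{Motivation and results}
Atai, Halln\"as and Langmann \cite{AHL} derived the kernel functions of the relativistic models of Ruijsenaars \cite{R} from one source identity, and they compared it with the corresponding identity for Calogero-Sutherland (CS) models \cite{L}. In the elliptic case the latter contains a derivative with respect to the modular parameter. It leads to the \emph{non-stationary elliptic CS equation}
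\begin{equation}\label{heat}
4\pi\ii k\,\frac{\partial\psi}{\partial\tau}+\sum_{j=1}^N\frac{\partial^2\psi}{\partial x_j^2}=2g(g-1)\sum_{i<j}V(x_i-x_j;\tau)\,\psi ,
\end{equation}
where $\im\tau>0$, $q=\ee^{2\pi\ii\tau}$, $V=-\partial_x^2\log s$, and
\[
s(x;\tau)=\frac{\sin\pi x}{\pi}\prod_{n\ge1}\frac{(1-q^n\ee^{2\pi\ii x})(1-q^n\ee^{-2\pi\ii x})}{(1-q^n)^2}.
\]
We call $-k$ the level. In the source identity it equals $g$ times the total mass; here it is a free parameter.

The Ruijsenaars models are usually viewed as deformations of the CS models. We prove a relation of a different kind: the hyperbolic Ruijsenaars model describes how the solutions of the \emph{non-relativistic} equation \eqref{heat} transform under the modular group. Such a relation is predicted by conformal field theory and by the $S$-duality conjecture for supersymmetric gauge theories \cite{T,AGT,W,HLP,BFHR}. For $N>2$ it has, to our knowledge, remained unproved; see Section~\ref{sec4}.

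We fix $N\ge2$ and parameters
\begin{equation}\label{par}
k>0,\qquad \omega=1+k,\qquad 0<\re g<\omega .
\end{equation}
We write $x_{ij}=x_i-x_j$, $x^2=\sum_jx_j^2$ and $z_j=\ee^{2\pi\ii x_j}$. Let $\Gamma_2$ be the double Gamma function with periods $1$ and $k$, and let $S_2(z)=\Gamma_2(\omega-z)/\Gamma_2(z)$.

The relativistic objects are as follows. Put
\[
w_N(y)=\frac1{N!}\prod_{i\ne j}\frac{S_2(\ii y_{ij})}{S_2(\ii y_{ij}+g)},\qquad K(z)=\frac1{S_2(\frac{\omega-g}2+\ii z)S_2(\frac{\omega-g}2-\ii z)} .
\]
The Halln\"as-Ruijsenaars eigenfunctions \cite{HR} are given by $J_1(y;p)=\ee^{-2\pi\ii yp/k}$ and
\[
J_N(y;p)=\int_{\R^{N-1}}\frac{\ee^{-2\pi\ii p_N(\sum y_i-\sum y'_j)/k}}{(\sqrt k\,S_2(g))^{N-1}}\prod_{i,j}K(y_i-y_j')\,J_{N-1}(y';p_1,\dots,p_{N-1})\,w_{N-1}(y')\,dy'.
\]
With $w=w_N$ and $\Psi(y;p)=J_N(y;p)\prod_{i\ne j}S_2(\ii p_{ij}+g)$, the \emph{Ruijsenaars transform} is
\begin{equation}\label{U}
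(Uf)(p)=k^{-N/2}\int_{\R^N}\Psi(y;p)f(y)\,w(y)\,dy .
\end{equation}

On the non-relativistic side, let $F_\lambda(x)$ be the Heckman-Opdam hypergeometric function of type $GL_N$, normalized by $F_\lambda(0)=1$, and let $\delta(x)=\prod_{i<j}(-2\ii\sin\pi x_{ij})$. For generic $\lambda\in\C^N$, equation \eqref{heat} has a unique formal solution
\begin{equation}\label{formal}
\ee^{-\pi\ii\tau\lambda^2/k}\,\delta(x)^g\sum_{n\ge0}q^nf_n(\lambda;x),\qquad f_0=F_\lambda,\quad f_n=\sum_{\beta\in\Z^N}r_{n,\beta}(\lambda)F_{\lambda+\beta},
\end{equation}
in which the sums over $\beta$ are finite and the $r_{n,\beta}$ are rational functions (Lemma~\ref{Lexp}). We multiply it by
\[
M(\lambda)=\prod_{i\ne j}\frac{\Gamma_2(\omega-g+\lambda_{ij})}{\Gamma_2(\omega+\lambda_{ij})},
\]
divide it by $\Theta^g$, where $\Theta=\prod_{i<j}(-2\pi\ii\, s(x_{ij};\tau))$, and put $\lambda=\ii y$. This gives
\begin{equation}\label{block}
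\cB(y;x,\tau)=M(\ii y)\,\ee^{\pi\ii\tau y^2/k}\prod_{i\ne j}\prod_{n\ge1}\Bigl(\frac{1-q^n}{1-q^nz_i/z_j}\Bigr)^{g}\;\sum_{n\ge0}q^nf_n(\ii y;x).
\end{equation}
Finally, let
\[
\Omega=\{(x,\tau):\ |\re x_{ij}|<1,\ |\im x_{ij}|<\im\tau\ \text{ for all }i,j\}.
\]

\begin{theorem}[Modular transformation]\label{Thm}
Assume \eqref{par}.

\noindent{\rm(a)} For $y\in\R^N$ the series \eqref{block} converges on $\Omega$, and $\cB$ is holomorphic in $(x,\tau,g)$. Locally uniformly in these variables, $|\cB(y;x,\tau)|\le C\exp(-\pi y^2\im\tau/k+C|y|)$.

\noindent{\rm(b)} If $(x,\tau)$ and $(x/\tau,-1/\tau)$ are in $\Omega$, then for all $p\in\R^N$
\begin{multline}\label{main}
k^{-N/2}\int_{\R^N}\Psi(y;p)\,\cB(y;x,\tau)\,w(y)\,dy\\
=(-\ii\tau)^{-h}\exp\Bigl(\frac{\pi\ii}{\tau}\Bigl(kx^2+g\sum_{i<j}x_{ij}^2\Bigr)\Bigr)\,\cB\Bigl(p;\frac x\tau,-\frac1\tau\Bigr),
\end{multline}
where
\[
h=\frac N2+\frac{N(N-1)}{2}\,\frac{g(\omega-g)}{k}.
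\]
\end{theorem}

For $N=1$, \eqref{main} is the formula for the Fourier transform of a Gaussian. The functions $\cB$ thus play the role of Gaussians for the Ruijsenaars transform. The case $x=0$ gives the $S$-duality of Nekrasov's series and of the four-sphere partition function (Corollaries~\ref{cor1} and \ref{cor2}).

The proof has three parts. First, moving particles along the period $\tau$ acts on $\lambda$ by Ruijsenaars difference operators. The transform $U$ diagonalizes these, so it produces quasi-periodic solutions in the modular dual variables. Second, when $g(g-1)$ is small, these solutions grow so slowly as $\tau\to0$ that a Liouville-type theorem identifies them up to a factor. Third, that factor is fixed by applying $U$ twice. The remaining values of $g$ follow by analytic continuation.

Section~\ref{sec2} contains the proof, and Section~\ref{sec3} the special case $x=0$. Earlier work is discussed in Section~\ref{sec4} and open problems in Section~\ref{sec5}. Appendix~\ref{appA} states the known facts we use about $\Gamma_2$, $F_\lambda$ and $\Psi$. Two proofs are deferred to Appendices~\ref{appB} and \ref{appC}.

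\section{Proof of main result}\label{sec2}
Throughout, $y=\im\lambda$ and $\re\lambda$ stays in a bounded set. We put $\gamma=\pi\re g/k$, and $\rho\in\R^N$ is the vector with $\rho_j-\rho_{j+1}=1$ and $\sum_j\rho_j=0$. The symbol $\Lambda(\lambda)$ stands for a finite product of factors $\max(1,|\ell(\lambda)|^{-1})$ with non-zero affine functions $\ell$. Like the constant $C$, it may change from line to line.

Our functions of $(\lambda,x)$ are meromorphic in $\lambda$ in the following sense: locally in $\lambda$, they become holomorphic in all variables after multiplication by finitely many affine functions of $\lambda$. By the identity theorem:
\begin{itemize}
\item[$(*)$] a polar hyperplane in $\lambda$ that is absent for $x$ in an open set is absent on the whole (connected) $x$-domain.
\end{itemize}

We start with a lemma that removes spurious singularities from estimates. It goes back to Fefferman and Stein \cite{FS}; a proof is in Appendix~\ref{appB}.

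\begin{lemma}\label{Lrem}
Let $u$ be holomorphic on a ball $B\subset\C^n$ with center $z$. If $|u|\le\ee^v$ almost everywhere, with $v\ge0$, then
\[
\log|u(z)|\le 2^{8n}\Bigl(\frac1{|B|}\int_Bv^{1/2}\Bigr)^2 .
\]
\end{lemma}

We apply it when $v$ is the sum of a constant, of $\log\Lambda$, and of a multiple of the inverse distance to finitely many real hyperplanes. The square roots of these terms have mean values that are bounded independently of the center of $B$.

\subsection{Series solutions}
Let $\zeta_j=z_j/z_{j+1}$ for $j<N$, and $\zeta_N=qz_N/z_1$. All $|\zeta_j|<1$ on
\[
\cC=\{(x,\tau):\ \im x_1>\dots>\im x_N>\im(x_1-\tau)\}.
\]
Let $\varrho$ be the smallest of the $N$ gaps in this chain of inequalities. We also need the tube
\[
\cA=\{\lambda:\ \re\lambda_1\ge\dots\ge\re\lambda_N\ge\re\lambda_1-k\}.
\]

\begin{lemma}\label{Lser}
Equation \eqref{heat} has a unique formal solution
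\[
\psi_\lambda(x,\tau)=\ee^{2\pi\ii\lambda\cdot x-\pi\ii\tau\lambda^2/k}\sum_{m\in\Z_{\ge0}^N}A_m(\lambda)\zeta^m,\qquad A_0=1,
\]
with rational $A_m$. On $\cC$, locally uniformly in $g$,
\begin{equation}\label{maj}
\sum_m|A_m(\lambda)\zeta^m|\le C\Lambda(\lambda)\exp\bigl(C_0|g(g-1)|/\varrho\bigr),\qquad C_0=\frac{\pi N^2}{6k}.
\end{equation}
The series has no poles within distance $1/2$ of $\cA$. For $\re\lambda=0$ we have $\sum_mA_m\zeta^m=1+O(\ee^{-2\pi\varrho})$ as $\varrho\to\infty$, uniformly in $\lambda$.
\end{lemma}

\begin{proof}
On $\cC$ we have $\sum_{i<j}V(x_{ij})=-4\pi^2\sum_\alpha\sum_{r\ge1}r\zeta^{r\alpha}$. Here $\zeta^\alpha$ runs through the monomials $q^nz_i/z_j$ with $i<j$, $n\ge0$ or $i>j$, $n\ge1$. At most $N$ of the $\alpha$ have a given degree $|\alpha|=\sum_j\alpha_j$. Write $\zeta^m=q^{m_N}z^\beta$. Then \eqref{heat} is equivalent to
\[
d_mA_m=2g(g-1)\sum_{\alpha,r}rA_{m-r\alpha},\qquad d_m=\beta^2+2\lambda\cdot\beta+2km_N .
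\]
Since $|m|=Nm_N+\rho\cdot\beta$, we have $\re d_m\ge2k|m|/N-C$. Hence $|d_m|\ge k|m|/N$, with finitely many exceptions.

By induction, $\sum_{|m|=n}|A_m|\le C\Lambda(\lambda)a_n$, where $C\Lambda$ is the product of $\max(1,k|m|/N|d_m|)$ over the exceptional $m\neq0$, and
\[
a_0=1,\qquad \frac{kn}Na_n=2N|g(g-1)|\sum_{j\ge1}\Bigl(\sum_{r|j}r\Bigr)a_{n-j}.
\]
This recursion gives $\sum_na_nX^n=\prod_{j\ge1}(1-X^j)^{-2N^2|g(g-1)|/k}$. Now \eqref{maj} follows from $-\sum_j\log(1-\ee^{-2\pi j\varrho})\le\pi/12\varrho$.

On $\cA$ we have $\re\lambda\cdot\beta+km_N\ge0$. So within distance $1/2$ of $\cA$ we have $\re d_m\ge\beta^2-|\beta|>0$ if $\beta\ne0$, and $d_m=2km_N>0$ if $\beta=0\ne m$. There are thus no poles, and $\Lambda$ is bounded for $\re\lambda=0$. The last claim follows from \eqref{maj} at $\varrho=1$.
\end{proof}

Let $\psi^0_\lambda$ be the trigonometric Harish-Chandra series, and let $c(\lambda)$, $c_0$ be as in Appendix~\ref{appA}. Put $\phi_\lambda=c(\lambda)\psi_\lambda$ and $\phi^0_\lambda=c(\lambda)\psi^0_\lambda$.

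\begin{lemma}\label{Lexp}
The formal solution \eqref{formal} exists and is unique. It equals $c_0^{-1}\sum_{u\in S_N}\phi_{u\lambda}$, and
\begin{equation}\label{phiq}
\phi_\lambda=\ee^{-\pi\ii\tau\lambda^2/k}\sum_{n\ge0}q^n\sum_\beta r_{n,\beta}(\lambda)\,\phi^0_{\lambda+\beta}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\sum_{i<j}V(x_{ij})=\sum_{i<j}\pi^2/\sin^2\pi x_{ij}-4\pi^2\sum_{n\ge1}q^nv_n$ with the symmetric Laurent polynomials $v_n=\sum_{r|n}r\sum_{i\ne j}(z_i/z_j)^r$. By the Pieri rule \eqref{pieri}, $v_nF_\lambda$ is a finite sum $\sum_\beta v_{n,\beta}(\lambda)F_{\lambda+\beta}$ with rational coefficients. So \eqref{formal} solves \eqref{heat} if and only if
\begin{equation}\label{rec}
(\beta^2+2\lambda\cdot\beta+2kn)\,r_{n,\beta}(\lambda)=2g(g-1)\sum_{n'<n}\sum_{\beta'}r_{n',\beta'}(\lambda)\,v_{n-n',\beta-\beta'}(\lambda+\beta').
\end{equation}
This determines the $r_{n,\beta}$, and $r_{n,u\beta}(u\lambda)=r_{n,\beta}(\lambda)$ for $u\in S_N$.

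Comparing exponents in \eqref{HO} shows that $\phi^0_\lambda$ obeys the same Pieri rule as $F_\lambda$. Thus both sides of \eqref{phiq} are formal solutions with the same $q^0$-term. If they differed, then a leading monomial $q^nz^\beta$ of the difference would have $n\ge1$ and $\beta^2+2\lambda\cdot\beta+2kn=0$. This is false for generic $\lambda$. Summing \eqref{phiq} over $S_N$ and using \eqref{HO} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm}(a)]
Near $\re\lambda=0$, the only poles of $\phi_\lambda$ are simple ones at $\lambda_{ij}=0$, and they cancel in the sum over $S_N$. By $(*)$, each $f_n$ is holomorphic there, for all $x$ with $|\re x_{ij}|<1$.

Let $(x,\tau)\in\Omega$ with distinct $\im x_j$. As $f_n$ is symmetric in $x$, we may assume $(x,\tau)\in\cC$. Then \eqref{maj} gives
\[
|q^nf_n(\lambda;x)|\le C\Lambda(\lambda)\exp(C|y|+C/\varrho),
\]
uniformly in $n$ and locally uniformly in $(x,\tau)\in\Omega$ and $g$. Lemma~\ref{Lrem}, applied in the variables $(\lambda,x)$, improves this to $C\ee^{C|y|}$ on any compact subset of $\Omega$. Using this bound for a slightly larger $|q|$, we get geometric convergence. With \eqref{Gas} this proves (a). It also shows that $\cB$ is real-analytic in $y$.
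\end{proof}

The uniqueness in Lemma~\ref{Lexp} implies $\cB(-y;-x,\tau)=\cB(y;x,\tau)$.

\subsection{Monodromy}
From now until the last step of the proof we assume $0<g<1$. Let $\sigma_i$ be the transposition $(i,i+1)$, and $\chi(\ell)=\sin\pi(\ell+g)/\sin\pi\ell$. On functions of $\lambda$ we define
\begin{gather*}
T_i=\ee^{\pi\ii g}+\chi(\lambda_{i,i+1})(\sigma_i-1),\qquad (\varpi f)(\lambda)=f(\lambda_N+k,\lambda_1,\dots,\lambda_{N-1}),\\
Y_j=T_j\cdots T_{N-1}\,\varpi\,T_1^{-1}\cdots T_{j-1}^{-1},\qquad \Sym f=\sum_{u\in S_N}u\Bigl(f\prod_{i<j}\chi(-\lambda_{ij})\Bigr).
\end{gather*}
A \emph{word} is a product of operators $T_i^{\pm1}$ and $\varpi^{\pm1}$. We use these standard facts about Cherednik's operators \cite{Mac}. The $Y_j$ commute. The operator $\Sym$ is a linear combination of words in the $T_i$. The elementary symmetric polynomials $e_r(Y)$ commute with the $T_i$, and they act on symmetric functions as
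\begin{equation}\label{Dr}
D_r=\sum_{|I|=r}\ \prod_{i\in I,\,j\notin I}\chi(\lambda_{ij})\ \prod_{i\in I}\ee^{k\partial/\partial\lambda_i}.
\end{equation}
In the variables $-\ii\lambda$, these are the hyperbolic Ruijsenaars operators.

We normalize the series solution as
\[
\cG(\lambda;x,\tau)=\frac{M(\lambda)\,\phi_\lambda(x,\tau)}{\prod_{i<j}\chi(-\lambda_{ij})},\qquad \cF=\Sym\cG=M(\lambda)\sum_{u\in S_N}\phi_{u\lambda}.
\]
Then $\cF(\ii y;x,\tau)=c_0\Theta^g\cB(y;x,\tau)$ on $\cC\cap\Omega$. By the reflection formula for $\Gamma$ and by \eqref{G2},
\begin{equation}\label{G}
\cG=\psi_\lambda\prod_{i<j}\frac{\Gamma_2(1-g+\lambda_{ij})\,\Gamma_2(1-g+k-\lambda_{ij})}{\Gamma_2(1+\lambda_{ij})\,\Gamma_2(1+k-\lambda_{ij})}.
\end{equation}
In particular, $\cG$ has no poles near $\cA$.

\begin{lemma}\label{Lwall}
Let $A$ be a connected component of $\{\xi\in\R^N:0<|\xi_{ij}|<1\text{ for }i\ne j\}$. Then $\cG$ continues analytically from $\cC$ to $\cD_A=\{(x,\tau)\in\Omega:\re x\in A\}$, meromorphically in $\lambda$. After crossing the wall $\im x_i=\im x_{i+1}$ it equals
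\begin{equation}\label{cross}
(T_i^{\pm1}\cG)(\lambda;\sigma_ix,\tau),
\end{equation}
with the upper sign if $\re x_i<\re x_{i+1}$. On $\cC$,
\begin{equation}\label{rot}
(\varpi\cG)(\lambda;x,\tau)=\ee^{2\pi\ii kx_1-\pi\ii k\tau}\,\cG(\lambda;(x_2,\dots,x_N,x_1-\tau),\tau).
\end{equation}
For every word $W$, each polar hyperplane of $W\cG$ is a polar hyperplane of $\cG$.
\end{lemma}

\begin{proof}
The coefficient of $q^n$ in \eqref{phiq} continues to the convex tube $A+\ii\R^N$. The coefficients in the connection formula \eqref{conn} are $1$-periodic in $\ell$. So \eqref{conn} also holds for $\phi_\lambda$, order by order in $q$. In terms of $\cG$ this is \eqref{cross} with the upper sign, and the lower sign follows by inversion.

Iterating \eqref{cross}, we get the bound $C\Lambda(\lambda)\ee^{C/\varrho}$, locally in $\lambda$, for all terms of the $q$-series and all orderings of the $\im x_j$. Multiply by the affine functions in $\Lambda$. By $(*)$ the terms become holomorphic in $\lambda$, and Lemma~\ref{Lrem} bounds them uniformly on the walls as well. Hence the series converges on $\cD_A$.

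The operators
\[
(L_j\psi)(x,\tau)=\ee^{2\pi\ii kx_j-\pi\ii k\tau}\,\psi(x-\tau e_j,\tau)
\]
commute and preserve \eqref{heat}. The substitution in \eqref{rot} permutes the $\zeta_j$ cyclically. So \eqref{rot} holds for $\psi_\lambda$, by comparison of the leading terms and uniqueness. The product in \eqref{G} is invariant under $\varpi$, which gives \eqref{rot} for $\cG$.

By \eqref{cross} and \eqref{rot}, $WT_i^{\pm1}\cG$ and $W\varpi^{\pm1}\cG$ arise from $W\cG$ by analytic continuation and substitutions in $x$. The last claim thus follows from $(*)$ by induction.
\end{proof}

We now take $\tau=\ii t$ with $t>0$, and
\[
A=\{\xi_1<\dots<\xi_N<\xi_1+1\},\qquad \cT=A+\ii\R^N .
\]

\begin{lemma}\label{Lloop}
The function $\cF$ extends to a solution of \eqref{heat} for $x\in\cT$ and $t>0$. It is holomorphic in $x$, holomorphic in $\lambda$ near $\{|\re\lambda_{ij}|\le k\}$, and
\begin{equation}\label{loop}
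e_r(L_1,\dots,L_N)\,\cF=D_r\,\cF,\qquad r=1,\dots,N.
\end{equation}
\end{lemma}

\begin{proof}
The set of $x$ such that both $x$ and $x-\tau e_j$ lie in $\cD_A$ is convex. Take a point in it for which $x'=(x_j,x_1,\dots,\widehat{x_j},\dots,x_N)$ lies in $\cC$. By \eqref{cross},
\begin{gather*}
\cG(x)=T_{j-1}\cdots T_1\,\cG(x'),\\
\cG(x-\tau e_j)=T_j\cdots T_{N-1}\,\cG(x_1,\dots,\widehat{x_j},\dots,x_N,x_j-\tau).
\end{gather*}
Together with \eqref{rot}, this gives $L_j\cG=Y_j\cG$ on that set.

The translates of $\cD_A$ by $\tau\Z^N$ cover $\cT$. We extend $\cG$ to them by $L^n\cG=Y^n\cG$, $n\in\Z^N$. To see that this is consistent, let $x$ and $x-\tau n$ be generic points of $\cD_A$. Up to interchanging them, one is reached from the other by repeatedly subtracting $\tau$ from the coordinate with the largest imaginary part. Each such step stays in $\cD_A$, so the case above applies.

It follows that $e_r(L)\cF=\Sym e_r(Y)\cG=D_r\cF$. By the last part of Lemma~\ref{Lwall}, $\cF$ has no poles near $\cA$. Since $\cF$ is symmetric in $\lambda$, it has none near $\{|\re\lambda_{ij}|\le k\}$. By $(*)$ this holds for all $x\in\cT$.
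\end{proof}

\subsection{Growth and uniqueness}

\begin{lemma}\label{Lgrow}
{\rm(i)} For $|\re\lambda_{ij}|\le k$ we have $|\cF(\lambda;x,\ii t)|\le C\ee^{-\pi ty^2/k+C|y|}$, locally uniformly in $x\in\cT$ and $t>0$.

\noindent{\rm(ii)} There is a constant $C_1$, depending only on $N$ and $k$, with the following property. For $0<t\le1/(N+1)$, $y\in\R^N$ and $x=\ii t(\eta+\ii\rho)$ with $\eta$ in a bounded subset of $\R^N$,
\[
|\cF(\ii y;x,\ii t)|\le C(1+|y|)^C\exp\Bigl(-\gamma\sum_{i<j}|y_{ij}|-\frac{\pi ty^2}k+Ct|y|+\frac{C_1|g(g-1)|}t\Bigr).
\]
\end{lemma}

\begin{proof}
In both cases $x/t$ and $t$ are bounded. Let $\varrho$ be the smallest distance of an $\im x_{ij}$, $i\ne j$, from $t\Z$, and suppose $\varrho>0$. By the last two lemmas, $\cF(\lambda;x)$ equals $(W\cG)(\lambda;x')$ up to a bounded factor. Here $x'\in\cC$ arises from $x$ by a permutation and a shift in $\tau\Z^N$, and $W$ is one of finitely many linear combinations of words.

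Each such $W$ is a finite sum of permutations and shifts in $k\Z^N$, with coefficients bounded by $C\Lambda(\lambda)$. So \eqref{maj}, \eqref{G} and \eqref{Gas} give
\[
\bigl|\ee^{\pi\ii\tau\lambda^2/k}\cF\bigr|\le C\Lambda(\lambda)(1+|y|)^C\exp\Bigl(-\gamma\sum_{i<j}|y_{ij}|+2\pi|y|\,|\re x|+\frac{C_0|g(g-1)|}\varrho\Bigr).
\]
The function on the left is holomorphic in $(\lambda,x)$, so Lemma~\ref{Lrem} gives (i).

For (ii), multiply that function by the constant $\exp(\gamma\sum_{i<j}|y^0_{ij}|)$. Apply Lemma~\ref{Lrem} in the variables $(\lambda,x/\tau)$, on the ball of radius $\min(k,1)/4$ around $(\ii y^0,\eta+\ii\rho)$. On this ball $|\re x|\le Ct$, and $\varrho/t$ is the smallest distance of a $\re(x_{ij}/\tau)$ from $\Z$. The term $C_0|g(g-1)|/\varrho$ is therefore replaced by $C_1|g(g-1)|/t$, with $C_1$ independent of $g$ and $\eta$.
\end{proof}

The next lemma is the Liouville-type theorem.

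\begin{lemma}\label{Lanc}
There is $\epsilon_0>0$, depending only on $N$ and $k$, such that the following holds for $|g(g-1)|<\epsilon_0$ and $p\in\R^N$ with $p^2<1/4$. Let $u$ solve \eqref{heat} for $\tau=\ii t$, $t>N+1$ and $(x,\tau)\in\cC$, and be holomorphic in $x$. Assume that
\[
u(x-e_j,\tau)=\ee^{2\pi p_j}u(x,\tau),\qquad \sup_{\eta\in[0,1]^N}|u(\eta+\ii\rho,\ii t)|\le C\ee^{\pi t/4k}.
\]
Then $u$ is a constant multiple of $\psi_{\ii p}$.
\end{lemma}

\begin{proof}
At $x=\eta+\ii\rho$, write $u=\ee^{-2\pi p\cdot x-\pi tp^2/k}v$. Then $v(\cdot,t)$ is a function on $\R^N/\Z^N$ with $L^2$-norm $\|v\|\le C\ee^{\pi t/2k}$, and
\[
\partial_tv=-\frac1{4\pi k}\Delta v+\frac1k\,p\cdot\nabla v+Wv .
\]
The potential $W$ is bounded by some $\epsilon$, and $\epsilon<\pi/4k$ if $\epsilon_0$ is small.

Let $v^0$ be the mean value of $v$, $v^\perp=v-v^0$, and $Q=\|v^\perp\|^2-|v^0|^2$. The drift term is skew-adjoint, so
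\[
\tfrac12\,\partial_tQ\ge\frac\pi k\|v^\perp\|^2-\epsilon\|v\|^2 .
\]
Where $Q>0$, this gives $\partial_tQ\ge2(\pi/k-2\epsilon)Q$. If $Q$ were positive at some time, it would thus grow faster than $\ee^{\pi t/k}$, which contradicts the bound on $\|v\|$. Hence $\|v^\perp\|\le|v^0|$ at all times.

The solution $\psi_{\ii p}$ also satisfies the assumptions, and its $v^0$ tends to $1$. For large $t_0$, subtract from $u$ the multiple of $\psi_{\ii p}$ that makes $v^0(t_0)=0$. Then $v(\cdot,t_0)=0$. Since $\partial_t\|v\|^2\ge-2\epsilon\|v\|^2$, we get $v=0$ for all $t\le t_0$. The multiple is therefore independent of $t_0$. Holomorphy in $x$ extends the identity to all of $\cC$.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm}(b)}
We use the transformation laws
\begin{equation}\label{smod}
s\Bigl(\frac x\tau;-\frac1\tau\Bigr)=\frac{\ee^{\pi\ii x^2/\tau}}\tau\,s(x;\tau),\qquad V\Bigl(\frac x\tau;-\frac1\tau\Bigr)=\tau^2V(x;\tau)-2\pi\ii\tau .
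\end{equation}
A direct computation with the second one shows that $u$ solves \eqref{heat} if and only if
\[
(\mathsf Su)(x,\tau)=(-\ii\tau)^{-d}\,\ee^{\pi\ii kx^2/\tau}\,u\Bigl(\frac x\tau,-\frac1\tau\Bigr),\qquad d=h-\frac{gN(N-1)}2,
\]
does. Moreover, $L_j\mathsf Su=\mathsf Su'$ with $u'(x,\tau)=u(x-e_j,\tau)$.

We take $g<1$ so close to $1$ that $|g(g-1)|<\epsilon_0$ and $C_1|g(g-1)|<\pi/8k$.

\medskip\noindent\emph{Step 1: decomposition into series solutions.}
For $p\in\R^N$, $x\in\cT$ and $\tau=\ii t$, define $u_p$ by
\[
(\mathsf Su_p)(x,\tau)=k^{-N/2}\int_{\R^N}\Psi(y;p)\,\cF(\ii y;x,\tau)\,w(y)\,dy .
\]
Write $\tilde x=x/\tau$ and $\tilde\tau=-1/\tau=\ii\tilde t$. The condition $x\in\cT$ means precisely that $(\tilde x,\tilde\tau)\in\cC$.

By Lemma~\ref{Lgrow}(i), Cauchy's estimates and \eqref{heat}, we may differentiate under the integral. So $u_p$ solves \eqref{heat}. By \eqref{loop} and \eqref{inter},
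\[
e_r(L)\,\mathsf Su_p=e_r(X)\,\mathsf Su_p,\qquad X_j=\ee^{2\pi p_j}.
\]
Let the $p_j$ be distinct. Then the quotient of $\C[L_1,\dots,L_N]$ by the relations $e_r(L)=e_r(X)$ is a sum of $N!$ copies of $\C$. Hence $u_p$ is a sum of $N!$ solutions whose multipliers under $\tilde x\to\tilde x-e_j$ are the permutations of $X$. Each of them is a fixed finite linear combination of translates of $u_p$ by $\Z^N$.

By \eqref{Psib}, $|\Psi(y;p)w(y)|\le C_\varepsilon\exp(\varepsilon|y|+\gamma\sum_{i<j}|y_{ij}|)$ for every $\varepsilon>0$. We combine this with Lemma~\ref{Lgrow}(ii) and integrate over $y$. For bounded $\eta$ and $\tilde t>N+1$ this gives
\[
|u_p(\eta+\ii\rho,\ii\tilde t)|\le C_\varepsilon\,\tilde t^{\,C}\exp\bigl((k\varepsilon^2+C_1|g(g-1)|)\,\tilde t\,\bigr).
\]
For small $\varepsilon$ the right-hand side is at most $C\ee^{\pi\tilde t/4k}$. If $p^2<1/4$, then Lemma~\ref{Lanc} applies to each of the $N!$ solutions. With $\lambda=\ii p$ we obtain
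\begin{equation}\label{dec}
u_p=\sum_{u\in S_N}b_u\,\cG(u\lambda;\tilde x,\tilde\tau),\qquad \tilde t>N+1,
\end{equation}
for some constants $b_u$.

\medskip\noindent\emph{Step 2: the formula holds up to a factor.}
We have $\cF=c_0\Theta^g\cB$, and $\cB$ is holomorphic and symmetric in $x$ near $0$. So near $\tilde x=0$, $u_p$ is $\delta(\tilde x)^g$ times a holomorphic symmetric function. Continuing it through the wall $\im\tilde x_i=\im\tilde x_{i+1}$ with $\re\tilde x_i<\re\tilde x_{i+1}$ therefore gives $\ee^{\pi\ii g}u_p(\sigma_i\tilde x)$.

We compare this with \eqref{cross} and \eqref{dec}. The $\cG(u\lambda)$ are linearly independent, so
\[
b_u\,\chi(\ell)=b_{\sigma_iu}\,\chi(-\ell),\qquad \ell=(u\lambda)_i-(u\lambda)_{i+1}.
\]
These relations determine the $b_u$ up to a common factor, and the coefficients of $\Sym\cG$ satisfy them. Thus $u_p$ is a multiple of $\cF(\ii p;\tilde x,\tilde\tau)$.

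Let $j(x,\tau)$ be the factor in front of $\cB$ on the right-hand side of \eqref{main}. By \eqref{smod}, we have shown that
\begin{equation}\label{kappa}
\bigl(U\cB(\cdot\,;x,\tau)\bigr)(p)=\kappa(p)\,j(x,\tau)\,\cB(p;x/\tau,-1/\tau)
\end{equation}
for some number $\kappa(p)$. By analytic continuation, this holds for all $(x,\tau)$ as in the theorem.

Both $U\cB$ and $\cB$ are real-analytic in $p$, and $\cB(p;\cdot,\cdot)$ never vanishes identically. Their proportionality thus extends from small generic $p$ to all $p\in\R^N$, with a real-analytic symmetric function $\kappa$.

\medskip\noindent\emph{Step 3: $\kappa$ is a sign.}
We first bound $\kappa$. For all real $p$, $u_p$ is a fixed multiple of $\kappa(p)\cF(\ii p;\tilde x,\tilde\tau)$. Applying $\prod_{i<j}(L_i-X_j)$ to $\mathsf Su_p$ isolates the term
\[
\kappa(p)\,M(\ii p)\,c(\ii p)\prod_{i<j}(X_i-X_j)\;\psi_{\ii p}(\tilde x,\tilde\tau).
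\]
At a fixed point $(\tilde x,\tilde\tau)$, this is $O(\ee^{C|p|})$ by Lemma~\ref{Lgrow}(i) and \eqref{Psib}. Choose that point with $\varrho$ large. Then the last part of Lemma~\ref{Lser}, together with \eqref{Gas}, gives $|\kappa(p)|\le C\ee^{Cp^2}$.

Let $(x',\tau')=(x/\tau,-1/\tau)$ and $\cB'=\cB(\cdot\,;x',\tau')$. Apply $U$ to \eqref{kappa}. Since $U^2$ is the reflection $y\to-y$, we get
\[
j(x,\tau)\,U(\kappa\cB')=\cB(\cdot\,;-x,\tau).
\]
On the other hand, \eqref{kappa} at $(x',\tau')$ reads $U\cB'=\kappa\,j(x',\tau')\,\cB(\cdot\,;-x,\tau)$, and $j(x,\tau)j(x',\tau')=1$. Hence $\kappa\,U(\kappa\cB')=U\cB'$. For $\tau'=\ii t$ with $t$ large, all integrals converge absolutely, and so
\[
\int_{\R^N}\bigl(\kappa(p)\kappa(y)-1\bigr)\Psi(y;p)\,\cB(y;x',\ii t)\,w(y)\,dy=0
\]
for $x'$ near $0$. We multiply by $\Theta^g$, use the symmetry in $y$, and continue in $x'$. This gives
\[
\int_{\R^N}H(y)\,\psi_{\ii y}(x',\ii t)\,dy=0\qquad\text{whenever }(x',\ii t)\in\cC,
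\]
where $H(y)=(\kappa(p)\kappa(y)-1)\Psi(y;p)M(\ii y)c(\ii y)w(y)$. The function $H$ is continuous and $O(\ee^{Cy^2})$.

Take $x'=-ty^0/k+\ii t^{1/4}\rho$. By Lemma~\ref{Lser}, $\psi_{\ii y}$ is then a $y$-independent multiple of
\[
\exp\bigl(-\pi t(y-y^0)^2/k-2\pi\ii t^{1/4}\rho\cdot(y-y^0)\bigr)\,(1+o(1)),\qquad t\to\infty,
\]
uniformly in $y$. Letting $t\to\infty$, we obtain $H(y^0)=0$ for every $y^0\in\R^N$. Since $\Psi$ is real-analytic in each argument and not identically zero, $\kappa(p)\kappa(y)=1$ for all $p,y$. So $\kappa$ is the constant $1$ or $-1$.

\medskip\noindent\emph{Step 4: conclusion.}
Consider \eqref{kappa} at $p=0$, $x=0$, $\tau=\ii$. At $g=1$ we have $\cB(y;0,\ii)=M(\ii y)\ee^{-\pi y^2/k}>0$, and $\Psi(y;0)>0$ by its integral representation. By continuity in $g$, $\kappa=1$ for all $g<1$ close to $1$.

Both sides of \eqref{main} are holomorphic in $g$ on the strip \eqref{par}, by part (a) and \eqref{Psib}. So \eqref{main} holds on the whole strip.\qed

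\section{Special cases}\label{sec3}
We now put $x=0$. For a partition $Y$ and a box $b$, let $a_Y(b)$ and $l_Y(b)$ be the arm and leg lengths of $b$ relative to $Y$; they are negative if $b\notin Y$. Nekrasov's instanton series \cite{N} for the $U(N)$ theory with adjoint matter (the $\mathcal N=2^*$ theory) is
\begin{gather*}
Z(\lambda;q)=\sum_{Y_1,\dots,Y_N}q^{\sum|Y_i|}\prod_{i,j=1}^N\prod_{b\in Y_i}\frac{(E_{ij}(b)-g)(\omega-E_{ij}(b)-g)}{E_{ij}(b)\,(\omega-E_{ij}(b))},\\
E_{ij}(b)=\lambda_{ij}-l_{Y_j}(b)+k\,(a_{Y_i}(b)+1).
\end{gather*}
Here the equivariant parameters are $1$ and $k$, which covers all positive values by homogeneity, and $g$ is the mass. Each coefficient of $q^n$ is understood as a rational function of $(\lambda,g,k)$. We remove the abelian contribution by setting
\[
\hat Z(\lambda;q)=Z(\lambda;q)\prod_{n\ge1}(1-q^n)^{N(1-g)(k-g)/k}.
\]

\begin{corollary}[$S$-duality of the instanton series]\label{cor1}
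Assume \eqref{par}. For $y\in\R^N$, the series $Z(\ii y;q)$ converges for $|q|<1$, and
\begin{equation}\label{nek}
\cB(y;0,\tau)=M(\ii y)\,\ee^{\pi\ii\tau y^2/k}\,\hat Z(\ii y;q).
\end{equation}
Consequently, for all $\tau$ in the upper half plane and $p\in\R^N$,
\begin{multline*}
M(\ii p)\,\ee^{-\pi\ii p^2/k\tau}\,\hat Z\bigl(\ii p;\ee^{-2\pi\ii/\tau}\bigr)\\
=\frac{(-\ii\tau)^h}{k^{N/2}}\int_{\R^N}\Psi(y;p)\,M(\ii y)\,\ee^{\pi\ii\tau y^2/k}\,\hat Z\bigl(\ii y;\ee^{2\pi\ii\tau}\bigr)\,w(y)\,dy .
\end{multline*}
\end{corollary}

In Appendix~\ref{appC} we prove \eqref{nek} as an identity of power series in $q$. The other claims then follow from Theorem~\ref{Thm}.

\begin{remark}
For $N=2$, both the recursion \eqref{rec} and the sum over partitions give
\[
\hat Z=1+\frac{2g(1-g)(k-g)(\omega-g)}{k\,(\lambda_{12}^2-\omega^2)}\,q+O(q^2).
\]
\end{remark}

Let $\Upsilon(z)=1/(\Gamma_2(z)\Gamma_2(\omega-z))$. Up to abelian factors, the partition function of the $\mathcal N=2^*$ theory on the round \cite{P} or squashed \cite{HH} four-sphere is
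\[
I(\tau)=\frac1{N!}\int_{\R^N}\prod_{i\ne j}\frac{\Upsilon(\ii y_{ij})}{\Upsilon(\ii y_{ij}+g)}\;\ee^{-2\pi y^2\im\tau/k}\,\hat Z(\ii y;q)\,\hat Z(\ii y;\bar q)\,dy .
\]

\begin{corollary}[$S$-duality on the four-sphere]\label{cor2}
Assume \eqref{par}. Then $I(\tau)$ converges absolutely, and $(\im\tau)^hI(\tau)$ is invariant under $SL_2(\Z)$.
\end{corollary}

\begin{proof}
We have $N!\,w(y)M(\ii y)^2=\prod_{i\ne j}\Upsilon(\ii y_{ij})/\Upsilon(\ii y_{ij}+g)$, and hence
\[
I(\tau)=\int_{\R^N}\cB(y;0,\tau)\,\cB(y;0,-\bar\tau)\,w(y)\,dy .
\]
By Theorem~\ref{Thm}(a), this converges and is holomorphic in $g$. It is clearly invariant under $\tau\to\tau+1$.

For real $g$, it is the squared norm of $\cB(\cdot\,;0,\tau)$ in $L^2(w)$, because $\cB(y;0,\tau)$ is even in $y$. Since $U$ is unitary, \eqref{main} gives $I(-1/\tau)=|\tau|^{2h}I(\tau)$. This extends to complex $g$ by analyticity.
\end{proof}

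The strip \eqref{par} contains the line $g\in\omega/2+\ii\R$ of physical masses.

\section{Comparison with previous results}\label{sec4}
\subsection{The non-stationary equation}
The series $\psi_\lambda$ is the affine Harish-Chandra series of Etingof and Kirillov \cite{EK}. Negu\c t \cite{Ne} identified it with a generating function for affine Laumon spaces. At suitable positive integer levels, \eqref{heat} has finite-dimensional spaces of theta function solutions. Their modular transformations are described by Macdonald polynomials at roots of unity \cite{EK,Ki,FSV}. Theorem~\ref{Thm} is the counterpart with continuous spectrum, in which $\Psi$ replaces these polynomials.

The appearance of the double affine Hecke algebra in the monodromy of elliptic CS problems is due to Cherednik \cite{Ch}. The idea that such monodromies act as difference operators on the label of a conformal block is that of Verlinde loop operators \cite{AGGTV}. Lemma~\ref{Lloop} is a precise version of it. A difference equation with a single step determines a kernel only up to periodic factors, and it does not show that an integral transformation exists at all. These points are settled by Lemmas~\ref{Lgrow} and \ref{Lanc} and by Step 3.

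\subsection{Conformal blocks and gauge theory}
By the AGT correspondence \cite{AGT,W}, \eqref{nek} is a normalized one-point conformal block of $A_{N-1}$ Toda theory on the torus, with a semi-degenerate insertion. In this language, Corollary~\ref{cor2} is the modular bootstrap equation.

For $N=2$ and $x=0$, the modular kernel was found by Teschner \cite{T}; see also \cite{HJS,HLP}. It is known to coincide with the two-particle Ruijsenaars eigenfunction \cite{BK}, whose relation to $SL_2(\Z)$ is studied in \cite{DKKSS}. Probabilistic methods give rigorous results on the corresponding Liouville blocks and correlation functions \cite{GRSS,GKRV}. We make no claim of novelty for this case.

For general $N$, gauge theory predicts that the kernel is the partition function of an $S$-duality wall \cite{HLP}, and that this function intertwines Ruijsenaars operators \cite{BFHR}. Corollary~\ref{cor1} proves that $\Psi$ is the modular kernel. The convergence of $Z$ for a non-real ratio of the equivariant parameters was studied in \cite{ABT}. In Corollary~\ref{cor1} this ratio is any positive number.

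\section{Final remarks}\label{sec5}
In the relativistic model that appears here, the two periods are $1$ and $k$. They come from the period of the potential and from the level in \eqref{heat}. The sign $k>0$ enters twice: it excludes small denominators in Lemma~\ref{Lser}, and it fixes the direction of time in Lemma~\ref{Lanc}. The following problems remain open here.
\begin{itemize}
\item Extend Theorem~\ref{Thm} to complex $k$, and find its replacement for $k<0$.
\item Prove the analogue for other root systems and for the deformed models of \cite{AHL}. Most of Section~\ref{sec2} is not specific to type $A$.
\item Show that $I(\tau)$ agrees with the torus one-point function of Toda theory defined by a path integral.
\end{itemize}

\appendix
\section{Special functions}\label{appA}
\subsection{Double Gamma function}
The function $1/\Gamma_2(z)$ is entire, with zeros at $z=-m-nk$ for integers $m,n\ge0$. They are simple if $k$ is irrational. Moreover,
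\begin{equation}\label{G2}
\Gamma_2(z)=\Gamma_2(z+k)\,\Gamma(z)/\sqrt{2\pi}.
\end{equation}
For bounded $a,a',\re z$ and $|\im z|\to\infty$, Barnes' asymptotic formula gives
\begin{equation}\label{Gas}
\log\left|\frac{\Gamma_2(a-g+z)\,\Gamma_2(a'-g-z)}{\Gamma_2(a+z)\,\Gamma_2(a'-z)}\right|=-\gamma|\im z|+O(\log|\im z|).
\end{equation}

\subsection{Heckman-Opdam functions}
The facts below are from \cite{HO,O}; for the domain of $F_\lambda$ see \cite{KO}. Let $\psi^0_\lambda=\ee^{2\pi\ii\lambda\cdot x}(1+\cdots)$ be the series in $\zeta_1,\dots,\zeta_{N-1}$ that solves
\[
\Bigl(\Delta-2g(g-1)\sum_{i<j}\frac{\pi^2}{\sin^2\pi x_{ij}}\Bigr)\psi^0_\lambda=-4\pi^2\lambda^2\,\psi^0_\lambda .
\]
It continues analytically along every path that avoids the hyperplanes $x_{ij}\in\Z$, meromorphically in $\lambda$. For $\im x_1>\dots>\im x_N$ and $|\re x_{ij}|<1$,
\begin{equation}\label{HO}
\sum_{u\in S_N}c(u\lambda)\psi^0_{u\lambda}=c_0\,\delta^gF_\lambda,\qquad c(\lambda)=\prod_{i<j}\frac{\Gamma(-\lambda_{ij})}{\Gamma(g-\lambda_{ij})},\qquad c_0=\prod_{j=1}^N\frac{\Gamma(g)}{\Gamma(jg)} .
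\end{equation}
The function $F_\lambda(x)$ is holomorphic for $\lambda\in\C^N$, $\re g>0$ and $|\re x_{ij}|<1$. It is symmetric in $\lambda$ and in $x$, and $F_\lambda(0)=1$, $F_{-\lambda}(-x)=F_\lambda(x)$.

By reduction to rank one, wall crossing is given by Gauss' connection formula. The continuation of $\phi^0_\lambda=c(\lambda)\psi^0_\lambda$ through $\im x_i=\im x_{i+1}$, with $-1<\re x_{i,i+1}<0$, is
\begin{equation}\label{conn}
\chi(-\ell)\,\phi^0_{\sigma_i\lambda}(\sigma_ix)+\bigl(\ee^{\pi\ii g}-\chi(\ell)\bigr)\,\phi^0_\lambda(\sigma_ix),\qquad \ell=\lambda_{i,i+1}.
\end{equation}
The Pieri rule \cite{vDE}, with $e_I=\sum_{i\in I}e_i$, is
\begin{equation}\label{pieri}
e_r(z^{\pm1})F_\lambda=\sum_{|I|=r}\ \prod_{i\in I,\,j\notin I}\frac{\lambda_{ij}\pm g}{\lambda_{ij}}\;F_{\lambda\pm e_I}.
\end{equation}

\subsection{Ruijsenaars transform}
We use the conventions of \cite{BK}, with periods $(k,1)$ and spectral variable $-p/k$. The function $\Psi$ is symmetric in $y$ and in $p$, and $\Psi(y;p)=\Psi(-y;-p)$. The duality and the coupling reflection of \cite{B2,B4} combine to $\Psi(y;p)=\Psi(p;y)$.

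For real $p$, $\Psi$ is holomorphic in $(g,y)$ when $|\im y_j|<(\omega-\re g)/2$. For every $\varepsilon>0$,
\begin{equation}\label{Psib}
|\Psi(y;p)|\le C_\varepsilon\exp\Bigl(C|p|+\varepsilon|\re y|-\gamma\sum_{i<j}|\re y_{ij}|\Bigr),
\end{equation}
locally uniformly in $g$ and $\im y$; see \cite{HR} and \cite[Proposition 1]{BK}. On $\R^N$ we have $|w(y)|\le C\exp(2\gamma\sum_{i<j}|y_{ij}|)$.

Let $0<g<1$, and write $D_r$ in the variables $y=-\ii\lambda$. Then $D_r\Psi=e_r(\ee^{-2\pi p})\Psi$, and $D_r$ is symmetric for the form $\int f_1(-y)f_2(y)w(y)\,dy$; see \cite[Section 3.1]{BK}. Hence
\begin{equation}\label{inter}
U(D_rf)=e_r(\ee^{2\pi p_1},\dots,\ee^{2\pi p_N})\,Uf
\end{equation}
for symmetric $f$ that are holomorphic near $\{|\im y_{ij}|\le k\}$ and have Gaussian decay there.

For real $g\in(0,\omega)$, $U$ is unitary on the symmetric functions in $L^2(\R^N,w)$ \cite{B3,BK}. Since $\overline{\Psi(y;p)}=\Psi(p;-y)$ for real arguments, it follows that $(U^2f)(y)=f(-y)$.

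\section{Proof of Lemma~\ref{Lrem}}\label{appB}
By scaling and a limit argument, we may assume that $B$ is the unit ball, $z=0$, and $u$ is holomorphic near $\bar B$. The function $\varphi=\max(\log|u|,0)$ is continuous and subharmonic, and $\varphi\le v$ almost everywhere.

Let $(1-|z|)^{4n}\varphi(z)$ attain its maximum at $z_1$, which we may assume to be positive. Put $r=(1-|z_1|)/2$. On the ball of radius $r$ around $z_1$ we have $\varphi\le2^{4n}\varphi(z_1)$. The mean value inequality on that ball gives
\[
\varphi(z_1)\le2^{2n}\varphi(z_1)^{1/2}\,r^{-2n}\,\frac1{|B|}\int_B\varphi^{1/2}.
\]
Therefore $\varphi(0)\le(2r)^{4n}\varphi(z_1)\le2^{8n}\bigl(|B|^{-1}\int_Bv^{1/2}\bigr)^2$.\qed

\section{Proof of \eqref{nek}}\label{appC}
We must show that $H(\lambda;q)=\sum_nq^nf_n(\lambda;0)$ equals $\hat Z(\lambda;q)$. All coefficients are rational in $(\lambda,g,k)$. So we may assume that $k$ is irrational, $0<g<1$ and $g\notin\Q+k\Q$.

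Consider the following properties of a series $X(\lambda;q)$ whose coefficients are rational symmetric functions of $\lambda$.
\begin{itemize}
\item[(i)] The coefficients have only simple poles. These lie on the hyperplanes $\lambda_{ij}=r+r'k$ with integers $r,r'\ge1$, which are the zeros of $M$.
\item[(ii)] On $\lambda_{12}=r+r'k$, with $\lambda'=\lambda-r(e_1-e_2)$,
\[
(MX)(\lambda;q)=q^{rr'}M(\lambda')\,X(\lambda';q).
\]
\item[(iii)] Coefficientwise, $X\to1$ as $\lambda\to\infty$ along generic lines.
\end{itemize}
They determine $X$. Indeed, suppose that two such series agree below order $q^n$. By (i) and (ii), the difference of their $q^n$-coefficients is a polynomial, and by (iii) it vanishes.

For $Z$, and hence for $\hat Z$, properties (i) and (ii) are the residue formula of Sysoeva and Bykov \cite{SB}, written in terms of $M$. It generalizes the recursion for $N=2$ in \cite{Po}. As $\lambda\to\infty$, $Z$ tends to the $N$-th power of its value for $N=1$. That value is $\prod_n(1-q^n)^{-(1-g)(k-g)/k}$ by \cite{CO}, so $\hat Z$ satisfies (iii). It remains to verify (i)--(iii) for $H$.

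For (iii), note that the coefficients in \eqref{pieri} tend to $1$. So $v_{n,\beta}$ tends to the coefficient of $z^\beta$ in $v_n$, and this is zero for $\beta=0$. Induction in \eqref{rec} gives $r_{n,\beta}\to0$ for all $n\ge1$. Since $f_n(\lambda;0)=\sum_\beta r_{n,\beta}(\lambda)$, (iii) follows.

For (i), call a hyperplane \emph{special} if it has the form $\lambda_{ij}=a$ with $a\in\pm g+\Z+k\Z$. Let $\cR$ be the ring of meromorphic functions of $\lambda$ with poles only on special hyperplanes. Let $\cR_0\subset\cR$ consist of those that are $\Z^N$-periodic.

The $\sigma_i$ and $\varpi$ generate the group $S_N\ltimes k\Z^N$, which preserves $\cR$ and $\cR_0$. We have
\[
\sigma_i=1+\chi(\lambda_{i,i+1})^{-1}\,(T_i-\ee^{\pi\ii g}),
\]
and $\chi(\lambda_{i,i+1})^{-1}\in\cR_0$. So every element of the group is a finite sum $\sum a_WW$ of words with coefficients $a_W\in\cR_0$.

By Lemma~\ref{Lwall}, no $W\cG$ has poles near $\cA$. The images of $\cA$ under the group cover $\C^N$, and thus $\cG\in\cR$. By Lemma~\ref{Lwall} again, $W\cF\in\cR$ for all words $W$. Expanding in $q$ and using $(*)$, we get $M(\lambda)f_n(\lambda;0)\in\cR$. By \eqref{pieri} and \eqref{rec}, the poles of $f_n$ are not special. This proves (i).

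For (ii), let $f=W\cF$. The function $T_1f$ has no poles on the hyperplanes $\lambda_{12}\in\Z$, whereas $\chi(\lambda_{12})$ does. Hence $f=\sigma_1f$ on these hyperplanes. The same is true for every $a_W\in\cR_0$, by periodicity. It is therefore true for $\lambda\mapsto\cF(\lambda+r'ke_1)$. This means that $\cF(\lambda)=\cF(\lambda')$ on $\lambda_{12}=r+r'k$. On that hyperplane, $\lambda'^2=\lambda^2-2krr'$. Comparing the coefficients of $q^n$ and continuing to $x=0$, we obtain (ii).\qed

\end{document}
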